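\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\B{\mathbb B}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\eps{\varepsilon}
\newtheorem{lem}{LEMMA}
\newtheorem{theo}[lem]{THEOREM}
\newtheorem{coro}[lem]{COROLLARY}
\newtheorem{prop}[lem]{PROPOSITION}

\begin{document}
\title[Hankel forms on Sobolev spaces]{Truncations and Carleson conditions for Hankel forms on Sobolev spaces of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We characterize by Carleson conditions the bounded Hankel forms on every pair of Hardy--Sobolev, Besov or Triebel--Lizorkin spaces of the unit ball, for all orders of smoothness and all exponents in $(1,\infty)$. The proof goes through the boundedness of a triangular truncation, which also extends the criterion of Maz'ya and Verbitsky to Sobolev spaces of any positive order on $\R^d$.
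\end{abstract}
\keywords{Hankel form, truncation, Hardy--Sobolev spaces, Carleson measure, weak product, Sobolev multiplier}
\subjclass{47B35 (32A37 42B35 46E35)}
\maketitle

\section{Statement of the results}

We show that a Hankel form on a Hardy--Sobolev space of the ball is bounded exactly when its symbol satisfies a Carleson condition. Let us begin by recalling the problem. Let $\B$ be the unit ball of $\C^d$, let $\delta(z)=1-|z|^2$, and let $R=\sum z_j\partial_j$. For $a>0$, denote by $\cH_a$ the Hilbert space with reproducing kernel $(1-\langle z,w\rangle)^{-a}$. It is a weighted Bergman space for $a>d$, the Hardy space for $a=d$, and the Hardy--Sobolev space of order $(d-a)/2$ for $a<d$. The {\sl Hankel form} with holomorphic symbol $b$ is defined on polynomials by
$$H_b(f,g)=\langle fg,b\rangle_{\cH_a}.$$
The question is whether its boundedness is equivalent to a Carleson embedding for a derivative of $b$.

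For $a\ge d$ this follows from the theorems of Nehari \cite{N} and of Coifman, Rochberg and Weiss \cite{CRW}. Other exponents are treated in \cite{PZ} for Bergman spaces and in \cite{T} for tent spaces, both of negative smoothness. Positive smoothness is harder. The case of the Dirichlet space of the disc, conjectured by Rochberg, was settled in \cite{ARSW}; see also \cite{CO1}. In the ball, Richter and Sunkes \cite{RSk} proved sufficiency for $a=1$. The proofs of necessity in \cite{ARSW,CO1} test the form on capacitary potentials, and so depend on positivity. For $1<a<d$ the real part of the kernel changes sign and the Pick property fails. In this range even the description of Carleson measures calls for non-homogeneous singular integrals \cite{VW}, and we know of no earlier proof of necessity for any such $a$.

We treat all orders together, and we do not restrict to Hilbert spaces. For $s\in\R$ and $1<p,q<\infty$, put
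$$\|u\|_{p,q,s}=\Big(\int_{\partial\B}\Big(\int_0^1|u(r\zeta)|^q\,\frac{r^{2d-1}dr}{(1-r^2)^{sq+1}}\Big)^{p/q}d\sigma(\zeta)\Big)^{1/p}.$$
The space $F^{p,q}_s$ consists of the holomorphic $f$ for which $\|\delta^m(1+R)^mf\|_{p,q,s}$ is finite. All nonnegative integers $m>s$ give equivalent norms, and polynomials are dense (see \cite{OF}). One obtains the Hardy--Sobolev spaces for $q=2$ and the Besov spaces for $q=p$, while $\cH_a=F^{2,2}_{(d-a)/2}$. Given two orders $s_1,s_2$, we fix throughout an integer
$$\ell>d+\max(|s_1|,|s_2|).$$

\begin{theo}\label{main}
Let $X=F^{p_1,q_1}_{s_1}$ and $Y=F^{p_2,q_2}_{s_2}$, with $s_i\in\R$ and $1<p_i,q_i<\infty$. Let $a>0$ and let $n\ge7\ell$ be an integer. Then $H_b$ is bounded on $X\times Y$ if and only if multiplication by $(1+R)^nb$ is bounded
$$\text{from }X\text{ to }F^{p_2',q_2'}_{d-a-n-s_2}\qquad\text{and}\qquad\text{from }Y\text{ to }F^{p_1',q_1'}_{d-a-n-s_1}.$$
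The norm of $H_b$ is comparable to the sum of the two multiplier norms.
\end{theo}

The choice $X=Y=\cH_a$ answers the question above.

\begin{coro}\label{hilbert}
For every $a>0$ and every large $n$, the form $H_b$ is bounded on $\cH_a\times\cH_a$ if and only if
$$\int_\B|f|^2\,|(1+R)^nb|^2\,\delta^{2n+a-d-1}\,dz\le C\|f\|_{\cH_a}^2,\qquad f\in\cH_a.$$
\end{coro}

By \cite{RSb}, this describes the dual of the weak product $\cH_a\odot\cH_a$.

The problem has a real counterpart. Let $J^s=(1-\Delta)^{-s/2}$ and $H^{s,p}=J^sL^p(\R^d)$.

\begin{theo}\label{real}
Let $s_1,s_2>0$, $1<p<\infty$, and let $V$ be a tempered distribution. The form $\langle V,fg\rangle$ is bounded on $H^{s_1,p}\times H^{s_2,p'}$ if and only if $J^{s_2}V$ and $J^{s_1}V$ are functions such that, for $f,g$ in the Schwartz class,
$$\|f\,J^{s_2}V\|_{p}\le C\|f\|_{H^{s_1,p}},\qquad\|g\,J^{s_1}V\|_{p'}\le C\|g\|_{H^{s_2,p'}}.$$
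\end{theo}

For $p=2$ and $s_1=s_2\in\{1,\frac12\}$, this is the criterion of Maz'ya and Verbitsky for Schr\"odinger forms \cite{MV1,MV2}. Still for $p=2$, equal orders less than $1$ are studied in \cite{CO2}, and unequal orders in \cite{GL}. Sufficient conditions for other parameters can be found in \cite{MS}.

Both theorems come from a statement on truncations. Bonami and Bruna \cite{BB} deduced from the Lacey--Thiele theorem \cite{LT} that, for $\kappa>0$, restricting a Hankel matrix $(b_{i+j})$ to $j\ge\kappa i$ multiplies its norm on $\ell^2$ by at most $C(\kappa)$. Bonami, Grellier and Kacim \cite{BGK} found an elementary route for Lipschitz symbols. They write the truncation as a bilinear singular integral and subtract a product. This leaves in the kernel an increment of a Lipschitz function, which removes the singularity.

Our argument runs in the opposite direction. In \cite{BGK} the symbols are known and the truncation is then estimated, whereas we estimate the truncation first and read off the symbols. Our symbols have no regularity to spare, but a similar Lipschitz increment will come from a cut-off along the levels of a maximal function of $f$. The matrix to be truncated is that of the form in a system of bumps, ordered by their size. We set up notation that covers both situations.

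\smallskip
{\sl Case (B).} Here $\Omega=Z=\B$, $\omega(z,w)=1-\langle z,w\rangle$, $d\tau=\delta^{-d-1}dz$ and $\nabla^j=R^j$. The spaces $X,Y$ are those of Theorem \ref{main}, and $\cX,\cY$ are the lattices with norms $\|\cdot\|_{p_i,q_i,s_i}$. Test functions are holomorphic near $\overline\B$, and $\Lambda(h)=\langle h,b\rangle_{\cH_a}$.

\smallskip
{\sl Case (E).} Here $Z=\R^d\times\{2^{-j}:j\ge0\}$, and $\Omega=\R^d$ is identified with $\R^d\times\{0\}$. Points are written $z=(x_z,\delta(z))$, and
$$\omega(z,w)=\big(|x_z-x_w|^2+(\delta(z)+\delta(w))^2\big)^{1/2}.$$
On each level $d\tau=\delta^{-d}dx$, and $\nabla^j$ is any partial derivative of order $j$. We take $X=H^{s_1,p}$, $Y=H^{s_2,p'}$,
$$\|u\|_\cX=\Big\|\Big(\sum_j4^{js_1}|u(\cdot,2^{-j})|^2\Big)^{1/2}\Big\|_p,$$
and $\cY$ likewise. Test functions are $C^\infty$, and $\Lambda(h)=\lim_{r\to\infty}\langle V,\theta(\cdot/r)^2h\rangle$, where $\theta\in C_c^\infty$ equals $1$ near $0$.

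\smallskip
In both cases we put $\rho=|\omega|$ and $k(z,w)=\delta(w)/\rho(z,w)$. In the spirit of \cite{FJ}, an {\sl $A$-molecule at} $w\in Z$ is a test function $h$ such that
\begin{equation}\label{mol}
|\nabla^jh(x)|\le k(x,w)^A\rho(x,w)^{-j},\qquad x\in\Omega,\quad0\le j\le\ell.
\end{equation}
Let $L=2\ell$, let $N\ge7\ell$ be real, and define on $Z\cup\Omega$
$$\phi_w=\Big(\frac{\delta(w)}{\omega(\cdot,w)}\Big)^\ell,\qquad\psi_w=\Big(\frac{\delta(w)}{\omega(\cdot,w)}\Big)^N,\qquad Pu=\int_Zu(w)\psi_w\,d\tau(w).$$
Up to constants, $\phi_w$ is an $\ell$-molecule and $\psi_w$ is an $N$-molecule. When the form is bounded, we call $H$ its extension to $X\times Y$. By approximation, $\Lambda(fg)=H(f,g)$ for linear combinations $f,g$ of $\ell$-molecules. In particular $\Lambda$ is defined on every $L$-molecule $h$, since $h=\phi_w\cdot(h/\phi_w)$ is such a product.

\begin{theo}\label{trunc}
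Assume that $\|H\|\le1$. Let $h_w$ be an $N$-molecule at $w$, with $w\mapsto h_w$ continuous from $Z$ to $Y$. Then, for $u,v$ bounded with compact support in $Z$,
\begin{align}
\Big|\iint_{\delta(w)\le\delta(z)}H(\psi_z,h_w)u(z)v(w)\,d\tau(z)d\tau(w)\Big|&\le C\|u\|_\cX\|v\|_\cY,\label{t1}\\
\int_Z|Pu(w)|\,|v(w)|\,|\Lambda(h_w)|\,d\tau(w)&\le C\|u\|_\cX\|v\|_\cY.\label{t2}
\end{align}
The constant depends only on $d$, $\ell$, $N$ and the parameters of $X,Y$.
\end{theo}

We write $\lesssim$ and $\simeq$ for inequalities with such constants, which may also depend on $a$ and $\kappa$. As a by-product, the theorem of \cite{BB} extends to the whole Hilbert scale.

\begin{coro}\label{degree}
Let $a,\kappa>0$, and let $f_i,g_j$ be the homogeneous parts of $f,g$. If $H_b$ is bounded on $\cH_a\times\cH_a$, then so is $\sum_{j\ge\kappa i}H_b(f_i,g_j)$, with norm $\lesssim\|H_b\|$.
\end{coro}

We do not consider exponents $p\le1$, nor product domains, where the scales are not linearly ordered.

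Section 2 derives Theorems \ref{main} and \ref{real} and Corollary \ref{degree} from Theorem \ref{trunc}, which is proved in Section 3. No capacity is used, and the Lacey--Thiele theorem enters only in Corollary \ref{degree}.

\section{The link between truncations and Carleson conditions}

We start with two lemmas, which serve again in Section 3. In both cases $\rho$ is symmetric, and
\begin{equation}\label{tri}
\rho(z,w)\le2\rho(z,y)+2\rho(y,w),\qquad k(z,w)\le2
\end{equation}
(for the ball, see \cite[5.1.2]{Ru}). We split $Z$ into cells $Q_\nu\ni w_\nu$ with $\tau(Q_\nu)\simeq1$, such that $\delta(w)\simeq\delta(w_\nu)$ and $\rho(\cdot,w)\simeq\rho(\cdot,w_\nu)$ for $w\in Q_\nu$. In case (B) they come from a lattice for the Bergman metric, and in case (E) they are the dyadic cubes. Up to a constant, a molecule at one point of a cell is a molecule at all its points. Let
$$Ku(z)=\int_Z\Big(\frac{\delta(z)\delta(w)}{\rho(z,w)^2}\Big)^\ell|u(w)|\,d\tau(w).$$
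We denote by $\eps_\nu$ independent random signs. By $\cM$ we denote the Hardy--Littlewood maximal operator, on the sphere with its non-isotropic balls or on $\R^d$.

\begin{lem}\label{synth}
The operator $K$ is bounded on $\cX$. Moreover, let $(h_{w,\nu})_\nu$ be a finite vector of test functions, measurable in $w$, which satisfies \eqref{mol} with $A=\ell$ in Euclidean norm. Then
$$\E\Big\|\sum_\nu\eps_\nu\int_Zu(w)h_{w,\nu}\,d\tau(w)\Big\|_X\lesssim\|u\|_\cX.$$
The same holds for $Y$ and $\cY$.
\end{lem}

With a single component, this gives $\|Pu\|_X\lesssim\|u\|_\cX$. It also gives $\|h\|_X\lesssim\|1_{Q_\nu}\|_\cX$ for an $\ell$-molecule $h$ at a point of $Q_\nu$.

\begin{proof}
Integrate first over a level $\delta(w)=t$, and call $u_t$ the restriction of $u$ to that level. Its contribution to $Ku(z)$ is
$$\lesssim\min\big(t/\delta(z),\delta(z)/t\big)^{\ell-d}\,\cM u_t,$$
the maximal function being taken at $z/|z|$ or at $x_z$. This has to be integrated against $r^{2d-1}dr/t$ with $t=1-r^2$, or summed over dyadic $t$. Since $\ell-d>|s_1|$, Schur's test and the Fefferman--Stein inequality (see \cite{GLY} for the sphere) show that $K$ is bounded.

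Let $g$ be the vector $(\int uh_{w,\nu}d\tau)_\nu$. In case (B), $\delta^\ell|(1+R)^\ell g|\lesssim Ku$. In case (E), let $\Delta_i$, $i\ge0$, be the usual inhomogeneous Littlewood--Paley operators. The part of $g$ coming from the level $2^{-j}$ has derivatives of order $m\le\ell$ bounded by $C2^{jm}\cM u_{2^{-j}}$. Hence
$$|\Delta_ig|\lesssim\sum_j\min(1,2^{(j-i)\ell})\,\cM\cM u_{2^{-j}}.$$
As $0<s_1<\ell$, the right side has $\cX$-norm $\lesssim\|u\|_\cX$. In both cases we finish with $\E\|\sum\eps_\nu G_\nu\|\lesssim\|(\sum|G_\nu|^2)^{1/2}\|$, which holds in $L^p(L^q)$ by the inequalities of Minkowski and Khintchine.
\end{proof}

All our error terms will be controlled by a square function. For $z\in Z$ and $t>0$, let
\begin{gather*}
u^*(z,t)=\int_Z\min\Big(\frac t{\rho(z,w)},\frac{\rho(z,w)}t\Big)^{1/2}k(z,w)^L|u(w)|\,d\tau(w),\\
Su(z)=\Big(\int_0^\infty u^*(z,t)^2\,\frac{dt}t\Big)^{1/2}.
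\end{gather*}
It is clear that
\begin{equation}\label{slow}
u^*(z,t')\le\max(t/t',t'/t)^{1/2}\,u^*(z,t).
\end{equation}
In particular $u^*(z,\delta(z))\lesssim Su(z)$. Together with Minkowski's inequality, this gives
\begin{equation}\label{sand}
\int_Z\Big(\frac{\delta(z)}{\rho(z,w)}\Big)^{1/2}k(z,w)^L|u|\,d\tau(w)\lesssim Su(z)\lesssim\int_Zk(z,w)^L|u|\,d\tau(w).
\end{equation}
For a large constant $C_1$, let $I(\mu)$ be the finite set of those $\nu$ for which $\rho(w_\mu,w_\nu)\le C_1\delta(w_\nu)$.

\begin{lem}\label{disc}
Let $c_\nu=Ku(w_\nu)$ and $\gamma_\mu=(\sum_{\nu\in I(\mu)}c_\nu^2)^{1/2}$. Then $Su\lesssim\gamma_\mu$ on $Q_\mu$. Every finite sum $f_\eps=\sum\eps_\nu c_\nu\phi_{w_\nu}$ satisfies $\|f_\eps\|_X\lesssim\|u\|_\cX$, for all choices of signs.
\end{lem}

\begin{proof}
The second assertion follows from Lemma \ref{synth}, because $Ku\simeq c_\nu$ on $Q_\nu$. For the first one, fix $z\in Q_\mu$. Let $A_0=\{w:\rho(z,w)>1/2\}$, let $A_j=\{w:2^{-j-1}<\rho(z,w)\le2^{-j}\}$ for $j\ge1$, and put $U_j=\int_{A_j}k(z,w)^L|u|\,d\tau$. By \eqref{sand} for $A_0$ and Young's inequality for the other sets, $Su(z)^2\lesssim\sum U_j^2$.

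If $w\in A_j$, then $\delta(z)$ and $\delta(w)$ are at most $2^{1-j}$. Let $Q_\nu$ contain the point with $\delta=2^{-j}$ on the radius, or the vertical line, through $z$. Then $\nu\in I(\mu)$ and $\rho(w_\nu,w)\lesssim\rho(z,w)$, so that
$$\frac{\delta(w_\nu)\delta(w)}{\rho(w_\nu,w)^2}\gtrsim k(z,w)^2.$$
Thus $U_j\lesssim c_\nu$, and each $\nu$ arises from boundedly many $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N=a+n$. By duality of mixed norms, the first multiplier condition means that
\begin{equation}\label{carl}
\int_\B|f|\,|v|\,|\beta|\,d\tau\le A\|f\|_X\|v\|_\cY
\end{equation}
for $\beta=\delta^N\overline{(1+R)^nb}$. The second one is the same inequality with $X$ and $Y$ exchanged.

By the Poisson formula, $\varphi\mapsto\varphi(r\cdot)$ is an average of the rotations $\varphi\mapsto\varphi(e^{it}\cdot)$. The same is then true of $(1+R)^{-1}\varphi=\int_0^1\varphi(r\cdot)dr$. These operators are therefore contractive for all our norms, the multiplier norms included. In particular,
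\begin{equation}\label{der}
\|\delta^mR^jf\|_\cX\lesssim\|f\|_X\qquad\text{for }\ell\le m\le2\ell,\quad0\le j\le m,
\end{equation}
and likewise for $Y$.

We also need a reproducing formula. Since $(R+c)\omega^{-c}=c\,\omega^{-c-1}$, the Bergman formula with kernel $\omega^{-N-2\ell}$ gives, for polynomials $h$ and a suitable constant $c_0$,
\begin{equation}\label{repro}
h=PDh,\qquad Dh=c_0\,\delta^{2\ell}(R+N)\cdots(R+N+2\ell-1)h.
\end{equation}
By \eqref{der}, $\|Df\|_\cX\lesssim\|f\|_X$.

Assume that $H_b$ is bounded. Up to a constant, $h_w=\delta(w)^N(1+R)^n\omega(\cdot,w)^{-a}$ is an $N$-molecule, and $\Lambda(h_w)=\beta(w)$. For a polynomial $f$, apply \eqref{t2} to $u=1_{\{|w|\le r\}}Df$ and let $r\to1$. Fatou's lemma gives \eqref{carl} with $A\lesssim\|H_b\|$, first for polynomials and then on $X$. The other condition follows by symmetry.

Conversely, assume that both multiplier norms are at most $1$. After a dilation, we may suppose that $b$ is holomorphic near $\overline\B$. From now on let
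$$\beta(w)=\Lambda(\psi_w)=c\,\delta(w)^N\,\overline{(R+a)\cdots(R+a+n-1)b(w)}.$$
This derivative of $b$ is obtained from $(1+R)^nb$ by applying a polynomial in $(1+R)^{-1}$. So \eqref{carl} and its symmetric version hold for the new $\beta$, with $A\lesssim1$. Apply \eqref{carl} to the sums $f_\eps$ of Lemma \ref{disc} and average. Since $|\phi_{w_\nu}|\gtrsim1$ on $Q_\mu$ for $\nu\in I(\mu)$, Khintchine's inequality yields
\begin{equation}\label{carlS}
\int_\B Su\,|v|\,|\beta|\,d\tau\lesssim\|u\|_\cX\|v\|_\cY.
\end{equation}
By \eqref{repro}, we have for every polynomial $h$
\begin{equation}\label{lam}
\Lambda(h)=\int_\B Dh\;\beta\,d\tau.
\end{equation}
Now $D(fg)$ is a linear combination of terms $\delta^{2\ell}R^if\,R^jg$ with $i+j\le2\ell$. By symmetry we may assume that $i\le\ell$. Then $v=\delta^{2\ell-i}R^jg$ satisfies $\|v\|_\cY\lesssim\|g\|_Y$, by \eqref{der}. If $i=0$ we use \eqref{carl}. If $i\ge1$, we differentiate $f=PDf$ and find from \eqref{sand} that $\delta^i|R^if|\lesssim S(Df)$, so that \eqref{carlS} applies. Thus $|H_b(f,g)|\lesssim\|f\|_X\|g\|_Y$.
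\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
We may assume that $\|H_b\|\le1$ and that $b$ is holomorphic near $\overline\B$. Unmarked norms are taken in $\cH_a$. Write $H^\vartheta(f,g)=\sum\vartheta(i,j)H_b(f_i,g_j)$, and let
$$\vartheta_0=\frac j{i+j+N},\qquad\vartheta_1=1_{j\ge\kappa i}.$$
Then $H^{\vartheta_0}(f,g)=\Lambda((R+N)^{-1}(fRg))$. The function $D(R+N)^{-1}(fRg)$ is a combination of the same terms as $D(fg)$. So $H^{\vartheta_0}$ is bounded, by Theorem \ref{main} and the argument just given.

Let $f^m$ be the sum of the $f_i$ with $2^m\le i+1<2^{m+1}$. From the identity $(i+j+N)^{-1}=\int_0^1r^{i+j+N-1}dr$ we get
\begin{align*}
|H^{\vartheta_0}(f^m,g^{m'})|&\lesssim2^{m'-m}\|f^m\|\|g^{m'}\|,\\
|H^{1-\vartheta_0}(f^m,g^{m'})|&\lesssim2^{m-m'}\|f^m\|\|g^{m'}\|.
\end{align*}
On the block $(m,m')$ we have $\vartheta_1=0$ if $m-m'>c(\kappa)$, and $\vartheta_1=1$ if $m'-m>c(\kappa)$. By orthogonality, $H^{\vartheta_1-\vartheta_0}$ is therefore bounded as soon as $H^{\vartheta_1}$ is uniformly bounded on the remaining blocks.

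On such a block $H^{\vartheta_1}(f^m,g^{m'})=\Lambda(h)$, where $h$ has degrees between $2^m-1$ and $C2^m$. We apply the dual form of the theorem of \cite{BB} on each circle $\{e^{it}\zeta\}$ and integrate over the sphere. This gives
$$\|h\|_{L^1(\sigma)}\lesssim\|f^m\|_{L^2(\sigma)}\|g^{m'}\|_{L^2(\sigma)}\simeq2^{m(a-d)}\|f^m\|\|g^{m'}\|.$$
Moreover $|\beta(w)|\le\|\psi_w^{1/2}\|^2\lesssim\delta(w)^a$, by Lemma \ref{synth}. Hence \eqref{lam} and Bernstein's inequality give
$$|\Lambda(h)|\lesssim2^{2\ell m}\|h\|_{L^1(\sigma)}\int_0^1r^{2^m-1}(1-r)^{2\ell+a-d-1}dr\lesssim\|f^m\|\|g^{m'}\|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Let $W=J^{s_2}V$. Either side of the equivalence implies that
\begin{equation}\label{besov}
\|\Delta_jV\|_\infty\lesssim2^{j(s_1+s_2)},\qquad\|\Delta_jW\|_\infty\lesssim2^{js_1},
\end{equation}
once its constants are normalized. The two bounds are equivalent. If the form is bounded, we note that $2^{-jd}\Delta_jV(x)$ is, up to a constant, the value of $\Lambda$ on a product of two $\ell$-molecules, and we use Lemma \ref{synth}. If the multiplier conditions hold, testing on bumps shows that the means of $|W|$ on balls of radius $2^{-j}$ are $\lesssim2^{js_1}$.

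By density we may work with Schwartz functions of compact spectrum. Write now $f_j=\Delta_jf$, and use Bony's decomposition
$$fg=T_fg+T_gf+\Theta(f,g),\quad T_fg=\sum_{i\le j-3}f_ig_j,\quad\Theta(f,g)=\sum_{|i-j|\le2}f_ig_j.$$
By \eqref{besov} and the positivity of the orders,
$$|\langle V,\Theta(f,g)\rangle|\lesssim\sum_{|i-j|\le2}2^{j(s_1+s_2)}\|f_ig_j\|_1\lesssim\|f\|_X\|g\|_Y.$$
In the same way, $|\langle W,\Theta(f,g)\rangle|\lesssim\|f\|_X\|g\|_{p'}$.

For $i\le j-3$, the spectrum of $f_ig_j$ lies in $2^{j-2}\le|\xi|\le2^{j+2}$. Let $\tilde\Delta_j$ be a smooth even annular multiplier equal to $1$ there. Put $u(x,2^{-i})=|f_i(x)|$, so that $\|u\|_\cX\simeq\|f\|_X$, and
$$f_i^\sharp(x)=2^{id}\int|f_i(y)|(1+2^i|x-y|)^{-N}dy.$$
Since $f_i$ has spectrum in $|\xi|\le2^{i+1}$, we have $|f_i|+2^{-i}|\nabla f_i|\lesssim f_i^\sharp$. Also $\sum_{i\le j}f_i^\sharp(x)\lesssim Pu(x,2^{-j})$, and $\sum_if_i^\sharp\lesssim Pu$ on $\Omega$.

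Assume that the form is bounded. For $w=(x,2^{-j})$ with $j\ge3$, we can write $\tilde\Delta_jW(x)=C2^{j(d-s_2)}\Lambda(h_w)$ with an $N$-molecule $h_w$. Put $h_w=0$ on the other levels. The function $v(x,2^{-j})=2^{-js_2}|g_j(x)|$ satisfies $\|v\|_\cY\simeq\|g\|_{p'}$ and $2^{-js_2}\sum_{i\le j}|g_i(x)|\lesssim Pv(x,2^{-j})$. Hence
$$|\langle W,T_fg+T_gf\rangle|\lesssim\int_Z(Pu\cdot v+Pv\cdot u)\,|\Lambda(h_w)|\,d\tau\lesssim\|f\|_X\|g\|_{p'}.$$
Here we used \eqref{t2}, its symmetric version, and monotone convergence. Thus $\|fW\|_p\lesssim\|f\|_X$, and the condition on $J^{s_1}V$ follows by symmetry.

Conversely, assume the two multiplier conditions. Let $G=J^{-s_2}g$, and let $\Gamma_j$ be the kernel of $J^{-s_2}\tilde\Delta_j$. For $i\le j-3$,
$$J^{-s_2}(f_ig_j)(x)-f_i(x)G_j(x)=\int\Gamma_j(x-y)\,[f_i(y)-f_i(x)]\,g_j(y)\,dy.$$
The bracket is $\lesssim2^{i-j}(1+2^j|x-y|)^{N+1}f_i^\sharp(x)$ in modulus, and $|g_j|\lesssim2^{-js_2}\cM G$. So the integral is $\lesssim2^{i-j}f_i^\sharp\,\cM\cM G$. Since $|\sum_{j\ge i+3}G_j|\lesssim\cM G$, summing first in $j$ gives $|J^{-s_2}T_fg|\lesssim Pu\cdot\cM\cM G$. By Lemma \ref{synth},
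$$|\langle V,T_fg\rangle|\lesssim\|W\,Pu\|_p\|G\|_{p'}\lesssim\|f\|_X\|g\|_Y.$$
The term $T_gf$ is symmetric.
\end{proof}

\section{Proof of Theorem \ref{trunc}}

For $t\ge0$, let $\Psi(z,w,t)=\delta(w)^N(\omega(z,w)+t)^{-N}$. Since $\operatorname{Re}\omega>0$,
\begin{equation}\label{size}
|\Psi(z,w,t)|+(\rho(z,w)+t)\,|\partial_t\Psi(z,w,t)|\lesssim\Big(\frac{\delta(w)}{\rho(z,w)+t}\Big)^N.
\end{equation}
Suppose that $z'\in Z\cup\Omega$ and $\rho(z,z')\le\rho(z,w)/4$. Then $\rho(z',w)\simeq\rho(z,w)$ by \eqref{tri}, and
\begin{equation}\label{hold}
|\Psi(z,w,t)-\Psi(z',w,t)|\lesssim\Big(\frac{\rho(z,z')}{\rho(z,w)}\Big)^{1/2}k(z,w)^N.
\end{equation}
This follows from $|\omega(z,w)-\omega(z',w)|^2\lesssim\rho(z,z')\rho(z,w)$, which is obvious in case (E). In case (B), write $\langle z-z',w\rangle=\langle z-z',w-z\rangle+\langle z-z',z\rangle$, and use $|z-y|^2\le2\rho(z,y)$ and $|\langle z-z',z\rangle|\le3\rho(z,z')$.

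Our first step is to freeze the larger bump in a product of two bumps.

\begin{lem}\label{prod}
Let $\delta(z)\le\delta(w)$, and let $h,g$ be $N$-molecules at $z,w$ respectively. Put $\alpha=\rho(z,w)$ and $k=k(z,w)$. Then, up to constants,
$$k^{-2L}gh\qquad\text{and}\qquad\big(\alpha/\delta(z)\big)^{1/2}k^{-L}\,\big(\psi_w-\psi_w(z)\big)h$$
are $L$-molecules at $z$.
\end{lem}

\begin{proof}
Let $x\in\Omega$, $r=\rho(x,z)$ and $j\le\ell$. Suppose first that $r\le\alpha/4$. Then $|\nabla^jg(x)|\lesssim k^N\alpha^{-j}\le k^Nr^{-j}$. For $\psi_w-\psi_w(z)$ we gain a further factor $(r/\alpha)^{1/2}$, using \eqref{hold} when $j=0$. Leibniz's rule bounds the derivatives of order $j$ of the two products by constants times
$$k^N(\delta(z)/r)^Nr^{-j}\qquad\text{and}\qquad(\delta(z)/\alpha)^{1/2}k^N(\delta(z)/r)^{N-1/2}r^{-j},$$
which is enough.

Suppose now that $r>\alpha/4$. The derivatives of order $i\le\ell$ of $g$ and of $\psi_w-\psi_w(z)$ are $\lesssim\delta(w)^{-i}\lesssim(r/\delta(z))^\ell r^{-i}$. For both products we obtain the bound $C(\delta(z)/r)^{N-\ell}r^{-j}$. It remains to note that $N-\ell\ge3L$ and $\delta(z)/r\le4\delta(z)/\alpha\le4k$.
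\end{proof}

On $Q_\mu$, let $\beta^*$ be the supremum of $|\Lambda(h)|$ over all $L$-molecules $h$ at $w_\mu$. Note that $|\Lambda(h_w)|\lesssim\beta^*(w)$. Lemma \ref{prod} gives
\begin{align}
\big|1_{\delta(w)\le\delta(z)}H(\psi_z,h_w)-\psi_z(w)\Lambda(h_w)\big|&\lesssim\Big(\frac{\delta(w)}{\rho(w,z)}\Big)^{1/2}k(w,z)^L\beta^*(w),\label{e1}\\
\big|1_{\delta(w)>\delta(z)}H(\psi_z,h_w)\big|&\lesssim k(z,w)^{2L}\beta^*(z).\label{e2}
\end{align}
When $\delta(w)>\delta(z)$, the first inequality only uses $|\psi_z(w)|=k(w,z)^N$. In view of \eqref{sand}, the next proposition disposes of the error in \eqref{e1}.

\begin{prop}\label{square}
We have
$$\int_Z\big(Su\,|v|+Sv\,|u|\big)\,\beta^*\,d\tau\lesssim\|u\|_\cX\|v\|_\cY.$$
\end{prop}

\begin{proof}
By symmetry it is enough to treat the first term, and we may assume that $u\ne0$. We keep the notation of Lemma \ref{disc}, and put $v_\mu=\int_{Q_\mu}|v|\,d\tau$. Take finitely many $\mu$, and for each of them an $L$-molecule $g_\mu$ at $w_\mu$ with $\Lambda(g_\mu)\ge0$. We have to estimate $\sum v_\mu\gamma_\mu\Lambda(g_\mu)$, and we do so by a factorization.

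Let $\nu\in I(\mu)$, $x\in\Omega$ and $r=\rho(x,w_\mu)$. Then $\delta(w_\mu)\lesssim\min(r,\delta(w_\nu))$ and $\rho(x,w_\nu)\lesssim r+\delta(w_\nu)$. For $j\le\ell$ it follows that
$$|\nabla^j(1/\phi_{w_\nu})(x)|\lesssim\delta(w_\nu)^{-j}\Big(1+\frac r{\delta(w_\nu)}\Big)^{\ell-j}\lesssim\Big(\frac r{\delta(w_\mu)}\Big)^\ell r^{-j}.$$
So $g_\mu/\phi_{w_\nu}$ is an $\ell$-molecule at $w_\mu$, up to a constant. By the definition of $\gamma_\mu$, the same holds in Euclidean norm for the vector $(c_\nu\gamma_\mu^{-1}g_\mu/\phi_{w_\nu})_{\nu\in I(\mu)}$. With $\nu$ ranging over the union of the sets $I(\mu)$, let
$$f_\eps=\sum_\nu\eps_\nu c_\nu\phi_{w_\nu},\qquad G_\eps=\sum_\mu v_\mu\sum_{\nu\in I(\mu)}\eps_\nu\frac{c_\nu}{\gamma_\mu}\,\frac{g_\mu}{\phi_{w_\nu}}.$$
Lemmas \ref{disc} and \ref{synth} give $\|f_\eps\|_X\lesssim\|u\|_\cX$ for all signs, and $\E\|G_\eps\|_Y\lesssim\|v\|_\cY$. Finally $\E(f_\eps G_\eps)=\sum v_\mu\gamma_\mu g_\mu$, so that
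$$\sum_\mu v_\mu\gamma_\mu\Lambda(g_\mu)=\E\,H(f_\eps,G_\eps)\lesssim\|u\|_\cX\|v\|_\cY.\qedhere$$
\end{proof}

By \eqref{e1}, \eqref{sand} and Proposition \ref{square}, inequality \eqref{t1} is a consequence of \eqref{t2}. To prove \eqref{t2}, we cut $u$ and $v$ into pieces on which the other half \eqref{e2} of the matrix is itself an error term. Let
$$\varphi_t(z)=\operatorname{Re}\int_Z\Psi(z,y,t)u(y)\,d\tau(y),\qquad M_t(z)=\sup_{t'\ge t}\varphi_{t'}(z),\qquad M=M_0.$$
Since $\varphi_t(z)\to0$ as $t\to\infty$, we have $M\ge(\operatorname{Re}Pu)_+$. Fix a $C^1$ function $\chi$ supported in $(1,2)$, with $0\le\chi\le2$ and $\int\chi=1$. For $\lambda\in2^\Z$ and a small constant $\eta>0$, put
$$u_\lambda=u\,\chi(M/\lambda)\,1_{\{Su\le\lambda\}},\qquad E_\lambda=\{4\lambda\le M<8\lambda,\ Su\le\eta\lambda\}.$$
Cutting along dyadic levels goes back to Maz'ya (see \cite{MS}), and the sets $E_\lambda$ are modelled on the good-$\lambda$ method of Burkholder and Gundy \cite{BG}.

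\begin{prop}\label{stop}
If $\eta$ is small enough, then
\begin{enumerate}
\item $|Pu_\lambda|\ge\lambda/2$ on $E_\lambda$;
\item $\displaystyle\int_{E_\lambda}k(z,w)^{2L}|v(w)|\,d\tau(w)\lesssim Sv(z)$ whenever $u_\lambda(z)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $z$. For $w\in Z$ we abbreviate $\alpha=\rho(z,w)$ and $k=k(z,w)$, and we put
$$\mathcal O(w)=k^{-L}u^*(z,\alpha).$$
By \eqref{slow}, $u^*(z,\alpha)\lesssim\int_\alpha^{2\alpha}u^*(z,t)\,dt/t$. Hence, by Fubini and Cauchy--Schwarz,
\begin{equation}\label{bil}
\int_Zk^{2L}\mathcal O(w)|v(w)|\,d\tau(w)\lesssim\int_0^\infty u^*(z,t)v^*(z,t)\frac{dt}t\le Su(z)Sv(z).
\end{equation}
We claim that $\mathcal O$ controls the oscillation of $M$ and of $Su$, in the sense that
\begin{equation}\label{osc}
|M(w)-M_\alpha(z)|\lesssim\mathcal O(w),\qquad Su(w)\lesssim Su(z)+\mathcal O(w).
\end{equation}
Split $u=u'+u''$, where $u'$ is the restriction of $u$ to $\{y:\rho(z,y)\ge4\alpha\}$. On this set $\rho(w,y)\simeq\rho(z,y)$, so that $Su'(w)\lesssim Su(z)$. On the same set, by \eqref{size} and \eqref{hold},
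$$|\Psi(w,y,t)-\Psi(z,y,t+\alpha)|\lesssim\big(\alpha/\rho(z,y)\big)^{1/2}k(z,y)^L.$$
On the complement we use $\rho(w,y)\ge\delta(w)/2=k\alpha/2$, which gives
$$k(w,y)^L+\Big(\frac{\delta(y)}\alpha\Big)^L\lesssim k^{-L}\,k(z,y)^L\Big(\frac{\rho(z,y)}\alpha\Big)^L.$$
The integral of the right side against $|u''|$ is $\lesssim\mathcal O(w)$. By \eqref{sand}, this proves that $Su''(w)\lesssim\mathcal O(w)$. By \eqref{size}, the left side also dominates $|\Psi(w,y,t)|+|\Psi(z,y,t+\alpha)|$. Altogether, $|\varphi_t(w)-\varphi_{t+\alpha}(z)|\lesssim\mathcal O(w)$ for all $t\ge0$, and \eqref{osc} follows.

We can now prove (2). If $u_\lambda(z)\ne0$, then $M_\alpha(z)\le M(z)\le2\lambda$ and $Su(z)\le\lambda$. For $w\in E_\lambda$ we have $M(w)\ge4\lambda$, so \eqref{osc} shows that $\mathcal O(w)\gtrsim\lambda$. By \eqref{bil}, the integral in (2) is $\lesssim\lambda^{-1}Su(z)Sv(z)\le Sv(z)$.

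To prove (1), let $z\in E_\lambda$. The function $t\mapsto M_t(z)$ is locally Lipschitz and decreases from $M(z)\ge4\lambda$ to $0$. It is locally constant where it differs from $\varphi_t(z)$. An integration by parts therefore gives, at the point $z$,
\begin{equation}\label{AY}
-\int_0^\infty\chi\Big(\frac{M_t}\lambda\Big)\partial_t\varphi_t\,dt=\int_0^\infty\frac{M_t}\lambda\,\chi'\Big(\frac{M_t}\lambda\Big)\partial_tM_t\,dt=-\lambda\int_1^2y\chi'(y)\,dy=\lambda.
\end{equation}
This is the identity behind the martingales of Az\'ema and Yor \cite{AY}. Since $\psi_w(z)=-\int_0^\infty\partial_t\Psi(z,w,t)\,dt$, subtracting \eqref{AY} leaves an increment of the Lipschitz function $\chi$:
\begin{multline}\label{comm}
\operatorname{Re}P\big(u\chi(M/\lambda)\big)(z)-\lambda\\
=-\operatorname{Re}\int_Z\int_0^\infty\Big[\chi\Big(\frac{M(w)}\lambda\Big)-\chi\Big(\frac{M_t(z)}\lambda\Big)\Big]\partial_t\Psi(z,w,t)\,dt\;u(w)\,d\tau(w).
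\end{multline}
As in \cite{BGK}, we may now take absolute values inside the integral. By \eqref{size}, $t|\partial_t\varphi_t(z)|\lesssim u^*(z,t)$. With \eqref{slow}, this implies that
$$|M_t(z)-M_\alpha(z)|\le\Big|\int_\alpha^t|\partial_r\varphi_r(z)|\,dr\Big|\lesssim\Big(\frac t\alpha+\frac\alpha t\Big)^{1/2}u^*(z,\alpha).$$
By \eqref{osc}, the bracket in \eqref{comm} is thus $\lesssim\lambda^{-1}(t/\alpha+\alpha/t)^{1/2}\mathcal O(w)$ in modulus. By \eqref{size}, the integral in $t$ is $\lesssim\lambda^{-1}k^N\mathcal O(w)$. Since $N\ge2L$, inequality \eqref{bil} with $v=u$ bounds the modulus of \eqref{comm} by $C\lambda^{-1}Su(z)^2$.

It remains to insert the factor $1_{\{Su\le\lambda\}}$. If $Su(w)>\lambda$ and $\eta$ is small, the second inequality of \eqref{osc} forces $\mathcal O(w)\gtrsim\lambda$. By \eqref{bil} again,
$$\int_{\{Su>\lambda\}}k^N|u(w)|\,d\tau(w)\lesssim\lambda^{-1}Su(z)^2.$$
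We conclude that $|\operatorname{Re}Pu_\lambda(z)-\lambda|\le C\eta^2\lambda$, which is at most $\lambda/2$ for small $\eta$.
\end{proof}

We can now prove \eqref{t2}. Choose $v_\lambda$ with $|v_\lambda|=|v|1_{E_\lambda}$, and with its argument such that $Pu_\lambda(w)v_\lambda(w)\Lambda(h_w)\ge0$. Put $G_\lambda=\int v_\lambda(w)h_w\,d\tau(w)$, and let $\lambda$ range over a finite set. The $u_\lambda$ live on disjoint sets, and so do the $v_\lambda$. Hence $\sum|u_\lambda|\le2|u|$ and $\sum|v_\lambda|\le|v|$. By Lemma \ref{synth},
$$\Big|\sum_\lambda H(Pu_\lambda,G_\lambda)\Big|=\Big|\E\,H\Big(\sum_\lambda\eps_\lambda Pu_\lambda,\sum_\lambda\eps_\lambda G_\lambda\Big)\Big|\lesssim\|u\|_\cX\|v\|_\cY.$$
Next, we integrate \eqref{e1} and \eqref{e2} against $|u_\lambda(z)v_\lambda(w)|$. Using \eqref{sand} for the first and Proposition \ref{stop}(2) for the second, we get
$$\Big|H(Pu_\lambda,G_\lambda)-\int_ZPu_\lambda\,v_\lambda\,\Lambda(h_w)\,d\tau\Big|\lesssim\int_Z\big(Su\,|v_\lambda|+Sv\,|u_\lambda|\big)\beta^*\,d\tau.$$
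We sum over $\lambda$ and apply Propositions \ref{square} and \ref{stop}(1). Since the finite set was arbitrary, we obtain
$$\sum_{\lambda\in2^\Z}\lambda\int_{E_\lambda}|v|\,|\Lambda(h_w)|\,d\tau\lesssim\|u\|_\cX\|v\|_\cY.$$
We have $M<8\lambda$ on $E_\lambda$, and $M\le8Su/\eta$ outside the union of the $E_\lambda$. One more application of Proposition \ref{square} gives
$$\int_Z(\operatorname{Re}Pu)_+\,|v|\,|\Lambda(h_w)|\,d\tau\le\int_ZM\,|v|\,|\Lambda(h_w)|\,d\tau\lesssim\|u\|_\cX\|v\|_\cY.$$
Adding this inequality for $u$, $-u$, $iu$ and $-iu$ yields \eqref{t2}, and Theorem \ref{trunc} is proved.\qed

\begin{thebibliography}{ARSW}
\bibitem[ARSW]{ARSW} N. Arcozzi, R. Rochberg, E. Sawyer, B. D. Wick, {\sl Bilinear forms on the Dirichlet space}, Anal. PDE 3 (2010); arXiv:0811.4107.
\bibitem[AY]{AY} J. Az\'ema, M. Yor, {\sl Une solution simple au probl\`eme de Skorokhod}, S\'eminaire de Probabilit\'es XIII, Lecture Notes in Math. 721 (1979).
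\bibitem[BB]{BB} A. Bonami, J. Bruna, {\sl On truncations of Hankel and Toeplitz operators}, Publ. Mat. 43 (1999).
\bibitem[BGK]{BGK} A. Bonami, S. Grellier, M. Kacim, {\sl Truncations of multilinear Hankel operators}, arXiv preprint (2004).
\bibitem[BG]{BG} D. L. Burkholder, R. F. Gundy, {\sl Extrapolation and interpolation of quasi-linear operators on martingales}, Acta Math. 124 (1970).
\bibitem[CO1]{CO1} C. Cascante, J. M. Ortega, {\sl On a characterization of bilinear forms on the Dirichlet space}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem[CO2]{CO2} C. Cascante, J. M. Ortega, {\sl Bilinear forms on non-homogeneous Sobolev spaces}, Forum Math. 32 (2020).
\bibitem[CRW]{CRW} R. R. Coifman, R. Rochberg, G. Weiss, {\sl Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).
\bibitem[FJ]{FJ} M. Frazier, B. Jawerth, {\sl A discrete transform and decompositions of distribution spaces}, J. Funct. Anal. 93 (1990).
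\bibitem[GL]{GL} S. Gala, P. G. Lemari\'e-Rieusset, {\sl Multipliers between Sobolev spaces and fractional differentiation}, J. Math. Anal. Appl. 322 (2006).
\bibitem[GLY]{GLY} L. Grafakos, L. Liu, D. Yang, {\sl Vector-valued singular integrals and maximal functions on spaces of homogeneous type}, Math. Scand. 104 (2009).
\bibitem[LT]{LT} M. Lacey, C. Thiele, {\sl On Calder\'on's conjecture}, Ann. of Math. 149 (1999).
\bibitem[MS]{MS} V. Maz'ya, T. Shaposhnikova, {\sl Theory of Sobolev multipliers}, Springer, 2009.
\bibitem[MV1]{MV1} V. Maz'ya, I. Verbitsky, {\sl The Schr\"odinger operator on the energy space: boundedness and compactness criteria}, Acta Math. 188 (2002).
\bibitem[MV2]{MV2} V. Maz'ya, I. Verbitsky, {\sl The form boundedness criterion for the relativistic Schr\"odinger operator}, Ann. Inst. Fourier 54 (2004).
\bibitem[N]{N} Z. Nehari, {\sl On bounded bilinear forms}, Ann. of Math. 65 (1957).
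\bibitem[OF]{OF} J. M. Ortega, J. F\`abrega, {\sl Holomorphic Triebel--Lizorkin spaces}, J. Funct. Anal. 151 (1997).
\bibitem[PZ]{PZ} J. Pau, R. Zhao, {\sl Weak factorization and Hankel forms for weighted Bergman spaces on the unit ball}, Math. Ann. 363 (2015); arXiv:1407.4632.
\bibitem[RSb]{RSb} S. Richter, C. Sundberg, {\sl Weak products of Dirichlet functions}, J. Funct. Anal. 266 (2014).
\bibitem[RSk]{RSk} S. Richter, J. Sunkes, {\sl Hankel operators, invariant subspaces, and cyclic vectors in the Drury--Arveson space}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem[Ru]{Ru} W. Rudin, {\sl Function theory in the unit ball of $\C^n$}, Springer, 1980.
\bibitem[T]{T} {\sl Weak factorization and Hankel forms for holomorphic Hardy type tent spaces}, preprint, arXiv:2612.14473 (2026).
\bibitem[VW]{VW} A. Volberg, B. D. Wick, {\sl Bergman-type singular integral operators and the characterization of Carleson measures for Besov--Sobolev spaces on the complex ball}, Amer. J. Math. 134 (2012).
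\end{thebibliography}
\end{document}
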